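\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\eb{\varepsilon}
\def\Dt{\partial_t}
\def\Pr{\operatorname{Pr}}
\def\tr{\operatorname{tr}}
\def\Cx{\mathcal C}
\def\HH{\mathbb H}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title[Entropy estimates and the diameter of Nielsen's geometry]{Entropy estimates for quantum systems with non-compact controls and the diameter of Nielsen's complexity geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We estimate the Kolmogorov entropy of the set of unitaries which $n$ qubits can reach under two-body Hamiltonians with no regularity in time. Such controls do not form a compact set. Projecting them nonlinearly onto a compact family, we obtain a bound which is almost linear, rather than quadratic, in the length of the control. The main application concerns the diameter of Nielsen's complexity geometry, for which the known bounds were $2^n$ and $4^n$ up to polynomial factors. We prove that it equals $4^n2^{-\Theta(\sqrt{n\log n})}$, and $4^n2^{-\Theta(\sqrt n)}$ if the interaction graph has bounded degree. The same holds for the complexity of a typical unitary. We also show that a path of length $L$ can be replaced, with error $\eb$, by a circuit of $\operatorname{poly}(n)L\,2^{O(\sqrt{\log n\log(L/\eb)})}$ gates, and that the last factor is necessary up to the constant in the exponent.
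\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Almost every unitary operator on $n$ qubits is hard to produce. If the cost is the number of two-qubit gates, this fact is well understood: $O(4^n)$ gates always suffice \cite{MVBS}, and a counting argument shows that a typical unitary needs $4^n/\operatorname{poly}(n)$ gates even if a constant error is allowed \cite{Kn}.

Much less is known when the system is driven continuously, i.e., by the equation
\begin{equation}\label{1.eq}
i\Dt U=H(t)U,\quad U\big|_{t=0}=1,\qquad H(t)=\sum_{P\in\mathcal P_1}h_P(t)P,
\end{equation}
where $\mathcal P_1$ is the set of one- and two-qubit Pauli operators and the controls $h_P$ are arbitrary integrable functions. The cost is now the length $L=\int\sum_P|h_P(t)|\,dt$, and the least length $\Cx(U)$ needed to reach $U$ is the \emph{geometric complexity} of $U$. This point of view is due to Nielsen \cite{Ni}, see also \cite{NDGD,DN}. In its Riemannian version the remaining Pauli directions are admitted too, but with a large penalty $q$. Up to polynomial factors, $\Cx(U)$ is also the minimal time needed to produce $U$ with bounded controls.

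The first question about this geometry is its size: \emph{how large is $\Cx(U)$ for the worst, or for a typical, unitary?} In the picture of complexity growth proposed by Brown and Susskind \cite{BS}, complexity increases linearly and saturates at a value of order $4^n$. The upper bound $O(4^n)$ is inherited from circuits.

Two methods have been used for lower bounds. The first one converts a path into a circuit and then counts circuits. Nielsen, Dowling, Gu and Doherty \cite{NDGD} averaged $H(t)$ over short time intervals and obtained $O(n^6L^3)$ gates. Estimates of this kind which are quadratic in $L$ can be found in \cite{PQSV,BL,Br2}. They give $2^n/\operatorname{poly}(n)$ for the diameter. The second method, due to Brown \cite{Br1}, is based on the Bishop--Gromov inequality, and for the metrics considered here it also stops at $2^n$. To the best of our knowledge, the gap between $2^n$ and $4^n$ has remained open, together with the question whether circuit size is essentially linear in the length.

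The difficulty is a lack of compactness. A control of bounded amplitude may oscillate arbitrarily fast, so it may carry unlimited information per unit time. High order product formulas \cite{WBHS} require bounds on the derivatives of $H(t)$. The algorithms of \cite{BCSWW} make almost linearly many calls to an oracle for $H(t)$, but for a measurable control this oracle need not be a small circuit.

The same difficulty occurs for uniform attractors of dissipative PDEs. There the entropy estimate of Chepyzhov and Vishik \cite{CV} becomes void if the external force is not translation-compact. Xiong, Kostianko, Sun and Zelik \cite{XKSZ} resolved this by a family of projectors $\Pr(\eb)$ which map the forces into a compact class. The discarded part of the force is not small, but its effect on the solution is at most $\eb$, so the entropy of the attractor is controlled by that of the projected forces. The projectors used in \cite{XKSZ} are linear averaging operators, but the scheme given there allows nonlinear ones.

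Our aim is to settle the above questions by means of this idea. For \eqref{1.eq}, linear averaging gives the quadratic bound again. We use instead a nonlinear projector which retains, on every short interval, the commutators up to an order depending on $\eb$. For the set $\mathcal B_L$ of unitaries reachable with length $L$, this gives the entropy estimate
\begin{equation}\label{1.ent}
\HH_\eb(\mathcal B_L)\le Cn^4L\,2^{3\sqrt{\log(2n)\log(L/\eb)}}.
\end{equation}
The last factor reflects a real effect: fast oscillations do make the system more efficient than any circuit. Our main result is that, for all large $n$,
\begin{equation}\label{1.main}
4^n\,2^{-5\sqrt{n\log n}}\le\max_U\Cx(U)\le4^n\,2^{-\frac15\sqrt{n\log n}},
\end{equation}
and that the lower bound holds for almost all $U$ in the sense of Haar measure, even if a constant error is allowed. Thus $4$ is the correct base, but the diameter is smaller than $4^n$ by more than any power of $n$.

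The exposition proceeds in the following order.

Section \ref{s2} fixes the notation and collects elementary facts on Pauli operators.

In Section \ref{s3}, we construct the projectors in an abstract setting and derive the general entropy estimate, see Theorem \ref{Th3}.

In Section \ref{s4}, we deduce \eqref{1.ent} and the almost linear bound for circuit size in terms of length, for an arbitrary interaction graph.

Section \ref{s5} gives lower bounds for random unitaries. In particular, the geometric complexity of a random circuit grows almost linearly for an exponentially long time.

In Section \ref{s6}, we prove \eqref{1.main} and its analogues for graphs of bounded degree and for finite penalties $q$, see Theorem \ref{Th6} and Corollary \ref{Cor.q}.

Finally, Section \ref{s7} contains two examples and some open problems.

\section{Preliminaries. Classes of controls and complexities}\label{s2}

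Throughout, $\log=\log_2$, $N=2^n$, $n\ge3$, and $c,C$ denote positive absolute constants. A Pauli string is a tensor product of $n$ matrices from $\{1,X,Y,Z\}$. Its support is the set of qubits where the factor is not $1$. Two strings either commute or anticommute, and their product is a string times a unimodular number. For a matrix $A=\sum_Pa_PP$, we denote by $\|A\|$ the operator norm and put
$$
\|A\|_2:=(N^{-1}\tr A^*A)^{1/2}=\Big(\sum|a_P|^2\Big)^{1/2},\qquad |A|:=\sum|a_P|.
$$
Then $\|A\|_2\le\|A\|\le|A|$, $|1|=1$ and $|AB|\le|A||B|$.

Let the qubits be the vertices of a connected graph $\Gamma$ of maximal degree $\Delta$. Let $\mathcal P_j$ be the set of strings $P\ne1$ whose support is contained in a connected set of at most $j+1$ vertices. Nielsen's geometry corresponds to the complete graph. A \emph{gate} is an arbitrary unitary acting on the two ends of an edge.

\begin{definition}
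The set $\mathcal B_L$ consists of the endpoints of all solutions of \eqref{1.eq} with $\int|H(t)|\,dt\le L$. For a unitary $U$, we set
\begin{gather*}
\Cx(U):=\min\{L:\ e^{i\phi}U\in\mathcal B_L\text{ for some }\phi\in\mathbb R\},\\
\Cx_*(U):=\min\{\Cx(V):\ \|U-V\|_2\le1/2\}.
\end{gather*}
The circuit complexity $G_\eb(U)$ is the least number of gates whose product $V$ satisfies $\|U-V\|\le\eb$.
\end{definition}

The minima are attained. Indeed, after a change of time we may assume that $|H(t)|\le L$ on $[0,1]$, and the endpoint is continuous in the weak star topology of controls. Clearly, $\Cx_*\le\Cx$ and $\Cx(UV)\le\Cx(U)+\Cx(V)$. Every gate has complexity at most $C$.

\begin{definition}
For a set $\mathcal S$ of unitaries, the Kolmogorov entropy $\HH_\eb(\mathcal S)$ is the logarithm of the least number of operator norm $\eb$-balls with unitary centers which cover $\mathcal S$.
\end{definition}

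For example, let $\mathcal S_G$ be the set of products of at most $G$ gates. Listing the edges and taking each gate from an $\eb/G$-net in $U(4)$, we get
\begin{equation}\label{2.circ}
\HH_\eb(\mathcal S_G)\le CG\log(nG/\eb),\qquad 0<\eb\le1/2.
\end{equation}

We will need the following properties of the sets $\mathcal P_j$.

\begin{proposition}\label{Prop2}
1) If $P\in\mathcal P_j$ and $Q\in\mathcal P_l$ anticommute, then $[iP,iQ]=\pm2iR$ with $R\in\mathcal P_{j+l}$.

2) $\#\mathcal P_k\le4n(2\Delta)^{2k}$.

3) Let $P\ne1$ be supported in a connected set of $w\ge2$ vertices. Then there are $j\le2w-3$, strings $Q_1,\dots,Q_j=P$ with $Q_1\in\mathcal P_1$, and strings $R_2,\dots,R_j\in\mathcal P_1$ such that $R_l$ anticommutes with $Q_{l-1}$ and $Q_l=\pm iR_lQ_{l-1}$.
\end{proposition}

\begin{proof}
1) The supports of $P$ and $Q$ intersect. So the union of the two connected sets is connected and has at most $j+l+1$ vertices.

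2) It suffices to consider connected sets with $2,\dots,k+1$ vertices. Going around a spanning tree, we see that each of them is the vertex set of a walk with $2k$ steps. There are at most $n\Delta^{2k}$ walks, and each set supports at most $4^{k+1}$ strings.

3) For $w=2$ take $j=1$. For $w\ge3$, let $u$ be a leaf of a spanning tree and let $v$ be its neighbor. It is enough to pass from $P$ to a nontrivial string with $P_u=1$ by at most two moves $P\mapsto\pm iRP$, where $R\in\mathcal P_1$ anticommutes with $P$. Indeed, such moves are reversible, and induction applies.

If $P_u=1$, no move is needed. If $P_u\ne1$ and $P_v\ne1$, take $R$ on the edge $uv$ with $R_u=P_u$ and $R_v\notin\{1,P_v\}$. Then $RP$ is trivial at $u$ and nontrivial at $v$. If $P_u\ne1$ and $P_v=1$, take $R_u\notin\{1,P_u\}$ and $R_v=X$, which leads to the previous case.
\end{proof}

\section{Projectors and entropy: an abstract scheme}\label{s3}

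In this section, $|\cdot|$ is any norm on the $N\times N$ complex matrices such that $|1|=1$, $\|A\|\le|A|$ and $|AB|\le|A||B|$. Let $\mathcal E_1\subset\mathcal E_2\subset\dots$ be finite sets of skew-Hermitian matrices, let $\mathfrak g_j$ be the real span of $\mathcal E_j$, and let $D_j:=\#\mathcal E_j$. We assume that
\begin{equation}\label{3.ass}
\Big|\sum_{E\in\mathcal E_j}c_EE\Big|=\sum_{E\in\mathcal E_j}|c_E|\quad(c_E\in\mathbb R),\qquad[\mathfrak g_j,\mathfrak g_l]\subset\mathfrak g_{j+l}.
\end{equation}
For an integrable function $\xi$ on an interval, $U_\xi$ denotes the endpoint of the solution of $\Dt U=\xi(t)U$ starting from $1$. Let $\mathcal H_L$ be the set of $\mathfrak g_1$-valued controls with $\int|\xi|\,dt\le L$, and put $\mathcal B_L:=\{U_\xi:\xi\in\mathcal H_L\}$.

For skew-Hermitian controls, $\|U_\xi-U_{\xi'}\|\le\int|\xi-\xi'|\,dt$. This alone says nothing about $\HH_\eb(\mathcal B_L)$, since $\mathcal H_L$ is not precompact in $L^1$. The next theorem is our main technical tool.

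\begin{theorem}\label{Th3}
Let \eqref{3.ass} hold, and let $L\ge1$, $0<\eb\le1/2$ and $k\in\mathbb N$. Then there are a number
\begin{equation}\label{3.K}
K\le100\,k^3D_k\,L\,(L/\eb)^{1/k},
\end{equation}
a fixed sequence $E_1,\dots,E_K\in\mathcal E_k$ and a map $\Pr(\eb):\mathcal H_L\to[-1,1]^K$, $\xi\mapsto(c_1,\dots,c_K)$, such that
\begin{equation}\label{3.err}
\|U_\xi-e^{c_1E_1}\cdots e^{c_KE_K}\|\le\eb/2\quad\text{for all }\xi\in\mathcal H_L.
\end{equation}
Consequently,
\begin{equation}\label{3.ent}
\HH_\eb(\mathcal B_L)\le K\log(4K/\eb).
\end{equation}
\end{theorem}

The vector $\Pr(\eb)\xi$ should be viewed as a piecewise constant $\mathfrak g_k$-valued control. As in \cite{XKSZ}, it is not close to $\xi$ in norm, and only the responses are close. The proof rests on the following lemma. Formal expansions of this type go back to Wilcox \cite{Wi} and Sussmann \cite{Su}, see also \cite{BLM}, and describing a rough control by finitely many iterated integrals is the starting point of rough path theory \cite{Ly}. What we need is a remainder bound which is independent of the dimension and grows slowly with the order.

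\begin{lemma}\label{Lem3}
Let $\xi\in\mathcal H_\delta$ and $\varrho:=5k^2\delta\le1$. Then there are real numbers $c_{j,E}$, $1\le j\le k$, $E\in\mathcal E_j$, such that $\sum_E|c_{j,E}|\le\varrho^j$ and
$$
\|U_\xi-V_1\cdots V_k\|\le\varrho^{k+1},\qquad V_j:=\prod_{E\in\mathcal E_j}e^{c_{j,E}E}.
$$
The order of the factors in $V_j$ is arbitrary, but fixed in advance.
\end{lemma}

\begin{proof}
\emph{Step 1. A class of entire functions.} Let $\mathcal G$ consist of the locally uniform limits of finite products of the functions $z\mapsto\exp(cz^jE)$, where $c\in\mathbb R$, $j\ge1$ and $E\in\mathcal E_j$. We claim that every $W\in\mathcal G$ satisfies, near $z=0$,
\begin{equation}\label{3.fil}
zW'(z)W(z)^{-1}=\sum_{l\ge1}z^lB_l\quad\text{with }B_l\in\mathfrak g_l.
\end{equation}
This is true for $W\equiv1$. If $W$ is multiplied on the left by $\exp(cz^jE)$, the series in \eqref{3.fil} becomes
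$$
jcz^jE+\exp(cz^j\operatorname{ad}_E)\sum_{l\ge1}z^lB_l,
$$
which has the same form by \eqref{3.ass}. Finally, \eqref{3.fil} survives locally uniform limits, since $W(0)=1$ and the spaces $\mathfrak g_l$ are closed.

The function $W_1(z):=U_{z\xi}$ belongs to $\mathcal G$. To see this, approximate $\xi$ in $L^1$ by step functions and apply the Lie--Trotter formula. Moreover, the Dyson series gives
$$
|W_1(z)-1|\le e^{|z|\delta}-1\le1\quad\text{for }|z|\le r_1:=\delta^{-1}\ln2.
$$

\emph{Step 2. Removing one order.} Suppose that $W_j\in\mathcal G$, that $W_j(z)=1+z^jA_j+O(z^{j+1})$, and that $|W_j-1|\le1$ for $|z|\le r_j$. The coefficient of $z^j$ in \eqref{3.fil} is $jA_j$. Hence $A_j=\sum_{E\in\mathcal E_j}c_{j,E}E$ with real coefficients. Put
$$
V_j(z):=\prod_{E\in\mathcal E_j}\exp(c_{j,E}z^jE),\qquad W_{j+1}:=V_j^{-1}W_j.
$$
Then $W_{j+1}\in\mathcal G$ and $W_{j+1}=1+O(z^{j+1})$. The maximum principle for $z^{-j}(W_j-1)$ gives
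\begin{equation}\label{3.sch}
\sum_E|c_{j,E}|=|A_j|\le r_j^{-j},\qquad|W_j(z)-1|\le s:=(|z|/r_j)^j\quad(|z|\le r_j).
\end{equation}
Therefore $|V_j^{-1}-1|\le e^s-1$, and $|W_{j+1}-1|\le e^s(1+s)-1\le1$ whenever $s\le1/3$. Thus the step can be repeated with $r_{j+1}:=3^{-1/j}r_j$.

\emph{Step 3. Conclusion.} Since $1+\frac12+\dots+\frac1k\le1+\ln k$, we have
$$
r_1\ge\dots\ge r_{k+1}\ge\frac{\ln2}{3k^{\ln3}\delta}\ge\frac1\varrho\ge1.
$$
So \eqref{3.sch} gives the bound on the coefficients and also $|W_{k+1}(1)-1|\le\varrho^{k+1}$. It remains to note that $U_\xi=V_1(1)\cdots V_k(1)W_{k+1}(1)$ and that all $V_j(1)$ are unitary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
Set
$$
M:=\big\lceil(5k^2L)^{1+1/k}(2/\eb)^{1/k}\big\rceil\le100\,k^2L(L/\eb)^{1/k},
$$
where we used $(10k^2)^{1/k}\le10$. Split the time interval into $M$ cells on each of which $\int|\xi|\,dt\le L/M$, and apply Lemma \ref{Lem3} on every cell with $\varrho=5k^2L/M\le1$. Let $\Pr(\eb)\xi$ be the list of all coefficients obtained. Its length is $K=M(D_1+\dots+D_k)\le MkD_k$, and the corresponding generators do not depend on $\xi$.

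Errors in a product of unitaries add up. So the total error is at most
$$
M\varrho^{k+1}=(5k^2L)^{k+1}M^{-k}\le\eb/2.
$$
This proves \eqref{3.K} and \eqref{3.err}.

Now round each $c_l$ with precision $\eb/(2K)$, using at most $4K/\eb$ values. This changes the product by at most $\eb/2$, which gives \eqref{3.ent}.
\end{proof}

\begin{remark}
For $k=1$, the projector just integrates $\xi$ over the cells. This is the time averaging used in \cite{XKSZ} and \cite{NDGD}, and \eqref{3.K} is then quadratic in $L$. For $k\ge2$, the projector is nonlinear and takes the control out of $\mathfrak g_1$. We gain in time resolution and pay with the number $D_k$ of directions.
\end{remark}

\section{Application 1. Circuit complexity versus geometric complexity}\label{s4}

We return to equation \eqref{1.eq} and put
$$
\Phi(x):=2^{3\sqrt{\log(2\Delta)\log x}},\qquad x\ge1.
$$

\begin{theorem}\label{Th4}
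Let $L\ge1$, $0<\eb\le1/2$ and $\Cx(U)\le L$. Then, for every $k\in\mathbb N$,
\begin{equation}\label{4.k}
G_\eb(U)\le1600\,k^4n(2\Delta)^{2k}\,L\,(L/\eb)^{1/k}.
\end{equation}
Moreover,
\begin{equation}\label{4.main}
G_\eb(U)\le Cn\Delta^2L\,\Phi(L/\eb),\qquad\HH_\eb(\mathcal B_L)\le Cn^4L\,\Phi(L/\eb).
\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{Prop2}, the sets $\mathcal E_j:=\{iP:P\in\mathcal P_j\}$ satisfy \eqref{3.ass}, and $D_k\le4n(2\Delta)^{2k}$. So Theorem \ref{Th3} applies with $\xi=-iH$.

If $R$ and $Q$ are anticommuting strings and $P=iRQ$, then
$$
e^{i\theta P}=e^{i\pi R/4}e^{i\theta Q}e^{-i\pi R/4}.
$$
By part 3) of Proposition \ref{Prop2}, every $e^{i\theta P}$ with $P\in\mathcal P_k$ is therefore a product of at most $4k$ gates. A global phase can be included in any gate. Hence $G_\eb(U)\le4kK$, which gives \eqref{4.k}.

Now let $\lambda:=\log(L/\eb)\ge1$ and $\mu:=\log(2\Delta)\ge2$, and choose $k:=\lceil\sqrt{\lambda/(2\mu)}\rceil\le2\sqrt\lambda$. Then
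$$
(2\Delta)^{2k}(L/\eb)^{1/k}=2^{2k\mu+\lambda/k}\le4\Delta^2\,2^{\sqrt{8\lambda\mu}}.
$$
Any fixed power of $\lambda$ is bounded by a constant times $2^{(3-\sqrt8)\sqrt{\lambda\mu}}$. This gives the first estimate in \eqref{4.main}. The second one follows in the same way from \eqref{3.ent}, since $\log(4K/\eb)\le C\lambda\log n$ and $n\Delta^2\log n\le n^4$.
\end{proof}

\begin{remark}
The circuits use no auxiliary qubits. The theorem bounds their size only, and says nothing about the classical cost of computing them from $H(t)$. A factor similar to $\Phi$ is familiar from product formulas for time-independent Hamiltonians \cite{BACS}, where other algorithms remove it. We will see in Corollary \ref{Cor.sharp} and Example \ref{Ex1} that here it cannot be removed.
\end{remark}

\section{Application 2. Lower bounds for random unitaries}\label{s5}

We combine \eqref{4.main} with the moment argument which is standard for circuit complexity, see e.g. \cite{BCHKP}. Let $U$ be a random unitary such that, for some integer $1\le t\le N^2/8$,
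\begin{equation}\label{5.mom}
\mathbb E\,|\tr V^*U|^{2t}\le2\,t!\quad\text{for every unitary }V.
\end{equation}

\begin{theorem}\label{Th5}
There is an absolute constant $c_1>0$ with the following property. If \eqref{5.mom} holds and $L:=c_1t/(n^4\Phi(t))\ge1$, then
$$
\mathbb P\big(\Cx_*(U)\le L\big)\le2^{1-t/2}.
$$
\end{theorem}

\begin{proof}
Put $d(U,V):=\min_\phi\|U-e^{i\phi}V\|_2$. This is a pseudometric, and $d(U,V)^2=2-2N^{-1}|\tr V^*U|$. By the Markov inequality,
$$
\mathbb P\big(d(U,V)\le1\big)=\mathbb P\big(|\tr V^*U|\ge N/2\big)\le2(4t/N^2)^t\le2^{1-t}.
$$
Summing over the centers of a $1/2$-covering, we obtain, for every set $\mathcal S$ of unitaries,
\begin{equation}\label{5.union}
\mathbb P\big(d(U,V)\le1/2\text{ for some }V\in\mathcal S\big)\le2^{\HH_{1/2}(\mathcal S)+1-t}.
\end{equation}
Take $\mathcal S=\mathcal B_L$. If $c_1$ is small, then $2L\le t$, and \eqref{4.main} gives $\HH_{1/2}(\mathcal B_L)\le Cn^4L\Phi(t)\le t/2$.
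\end{proof}

\begin{corollary}\label{Cor.haar}
Let $U$ be Haar distributed and let $n$ be large. Each of the inequalities
\begin{equation}\label{5.haar}
\Cx_*(U)\ge c\,n^{-4}4^n\,2^{-3\sqrt{2n\log(2\Delta)}},\qquad G_{1/2}(U)\ge c\,n^{-1}4^n
\end{equation}
holds with probability at least $1-2^{1-4^n/16}$.
\end{corollary}

\begin{proof}
The number $\mathbb E|\tr U|^{2t}$ is the dimension of the commutant of the representation $U\mapsto U^{\otimes t}$. By Schur--Weyl duality, this commutant is spanned by $t!$ permutations. So \eqref{5.mom} holds with $t=N^2/8$, and Theorem \ref{Th5} gives the first inequality. The second one is classical \cite{Kn}, and follows from \eqref{5.union} and \eqref{2.circ}.
\end{proof}

Next, let $\Gamma$ be complete. Let $U_T$ be the product of $T$ independent Haar distributed gates, each applied to a uniformly chosen pair of qubits. Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHH} proved that, for $t\le c_02^{n/2}$ and $T\ge C_0n^4t$, the law of $U_T$ is a $t$-design with multiplicative error at most one. Here $c_0$ and $C_0$ are absolute constants. In particular, the map
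$$
A\mapsto2\,\mathbb E_{\rm Haar}\,U^{\otimes t}A(U^*)^{\otimes t}-\mathbb E\,U_T^{\otimes t}A(U_T^*)^{\otimes t}
$$
is completely positive. They deduced the linear growth of \emph{circuit} complexity. The quadratic estimates mentioned in Section \ref{s1} turn this into growth of order $T^{1/2}$ for the geometric complexity. We obtain the exponent $1$.

\begin{corollary}
Let $n\to\infty$, $T\le2^{n/2}$ and $\log T/\log n\to\infty$. Then, with probability tending to one,
$$
T^{1-o(1)}\le\Cx_*(U_T)\le\Cx(U_T)\le CT.
$$
\end{corollary}

\begin{proof}
Take $t=\lfloor T/(C_0n^4)\rfloor$. If $\omega$ is the maximally entangled unit vector, then $\tr V^*U=N\langle(V\otimes1)\omega,(U\otimes1)\omega\rangle$. Applying the above map, tensored with the identity, to the projector on $\omega^{\otimes t}$, we therefore get \eqref{5.mom}. It remains to use Theorem \ref{Th5} and to note that $n^8\Phi(T)=T^{o(1)}$.
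\end{proof}

\section{Application 3. The diameter of Nielsen's geometry}\label{s6}

We can now state the main result of the paper.

\begin{theorem}\label{Th6}
There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$. If $\Gamma$ is the complete graph, then
\begin{equation}\label{6.all}
4^n\,2^{-5\sqrt{n\log n}}\le\max_U\Cx(U)\le4^n\,2^{-\frac15\sqrt{n\log n}}.
\end{equation}
If $\Gamma$ is any connected graph of maximal degree $\Delta$, then
\begin{equation}\label{6.loc}
4^n\,2^{-5\sqrt{n\log(2\Delta)}}\le\max_U\Cx(U)\le4^n\,2^{-\frac15\sqrt n}.
\end{equation}
In both cases, the lower bound holds for $\Cx_*(U)$ outside a set of Haar measure at most $2^{1-4^n/16}$.
\end{theorem}

The lower bounds follow from \eqref{5.haar}, since $3\sqrt2<5$. For the upper bounds, we reverse the mechanism of Section \ref{s3} and use fast oscillations to produce many small rotations at little cost. The first lemma is a quantitative instance of the ball-box principle of sub-Riemannian geometry. Exact pulse sequences with a cost of this type were given by Clinton, Bausch and Cubitt \cite{CBC}. We include a proof in order to track the dependence on $w$.

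\begin{lemma}\label{Lem.rot}
Let $P\ne1$ be supported in a connected set of $w\ge2$ vertices. Then
$$
\Cx(e^{i\theta P})\le3\cdot4^w|\theta|^{1/(2w)}\quad\text{for all }\theta\in\mathbb R.
$$
\end{lemma}

\begin{proof}
Changing the global sign, we may assume that $|\theta|\le\pi/2$. Let $R$ and $Q$ be anticommuting Hermitian involutions and let $P=iRQ$. Choose $0\le\alpha\le\pi/4$ and $|\beta|\le\pi/2$ with $\sin\beta\sin2\alpha=\sin\theta$. Then
$$
e^{-i\alpha Q}e^{i\beta R}e^{i\alpha Q}=\cos\beta+i\sin\beta\cos2\alpha\,R+i\sin\theta\,P.
$$
The complex number $\cos\beta+i\sin\beta\cos2\alpha$ equals $e^{2i\gamma}\cos\theta$ with $2|\gamma|\le|\beta|$. Since $P$ anticommutes with $R$, we have $e^{-i\gamma R}Pe^{-i\gamma R}=P$. Hence
\begin{equation}\label{6.five}
e^{i\theta P}=e^{-i\gamma R}\,e^{-i\alpha Q}\,e^{i\beta R}\,e^{i\alpha Q}\,e^{-i\gamma R}.
\end{equation}

Take the strings $Q_1,\dots,Q_j$ from Proposition \ref{Prop2} and put $s:=|\sin\theta|$. We claim that
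$$
\Cx(e^{i\theta Q_l})\le K_ls^{1/l},\qquad K_1:=\pi/2,\quad K_l:=2K_{l-1}+\pi.
$$
This is clear for $l=1$. For $l\ge2$, apply \eqref{6.five} with $Q=\pm Q_{l-1}$, $R=R_l$, $\sin2\alpha=s^{1-1/l}$ and $|\sin\beta|=s^{1/l}$. As $\sin\alpha\le\sin2\alpha$, the two rotations about $Q$ cost at most $2K_{l-1}s^{1/l}$. The three rotations about $R$ cost $|\beta|+2|\gamma|\le\pi s^{1/l}$. This proves the claim.

Finally, $K_j\le3\cdot2^j$, $j\le2w$ and $s\le\min\{1,|\theta|\}$.
\end{proof}

We next consider diagonal unitaries, using their standard Walsh expansion. For $y\in\mathbb F_2^n$, let $Z^y$ be the string with factors $Z$ at the positions where $y$ equals $1$.

\begin{lemma}\label{Lem.diag}
Let $\mathcal F\subset\mathbb F_2^n\setminus\{0\}$ be a nonempty set such that each $Z^y$, $y\in\mathcal F$, is supported in a connected set of $w\ge2$ vertices. Then every diagonal unitary $D$ satisfies
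\begin{equation}\label{6.diag}
\Cx(D)\le\Lambda:=C\,2^n\Big(\frac{n^4}{\#\mathcal F}+2^{2w-n/(4w)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $D=e^{i\varphi}$, where $\varphi=\sum_y\varphi_yZ^y$ is real and diagonal with $\|\varphi\|\le\pi$. Then $\sum_y\varphi_y^2\le\pi^2$, and the Jensen inequality gives
\begin{equation}\label{6.jen}
\sum_y|\varphi_y|^{1/(2w)}\le2^n(\pi^22^{-n})^{1/(4w)}\le2\cdot2^{n-n/(4w)}.
\end{equation}

The group $GL_n(\mathbb F_2)$ acts transitively on nonzero vectors. Choose $J:=\lceil n2^n/\#\mathcal F\rceil$ independent uniform elements $M_1,\dots,M_J$ of this group. A given $y\ne0$ lies in none of the sets $M_l\mathcal F$ with probability at most $e^{-n}$. Since $2^ne^{-n}<1$, some choice covers all nonzero vectors. Fix such a choice and subsets $\mathcal F_l\subset\mathcal F$ such that the sets $M_l\mathcal F_l$ form a partition of $\mathbb F_2^n\setminus\{0\}$.

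The permutation $T_l$ of the computational basis given by $x\mapsto(M_l^{\top})^{-1}x$ satisfies $T_lZ^yT_l^*=Z^{M_ly}$. By Gaussian elimination, $T_l$ is a product of $O(n^2)$ CNOT operations. Each of them is a product of $O(n)$ gates on the edges of $\Gamma$, using swaps. Thus $\Cx(T_l^{\pm1})\le Cn^3$. Since all $Z^y$ commute,
$$
D=e^{i\varphi_0}\prod_{l=1}^JT_l\Big(\prod_{y\in\mathcal F_l}\exp(i\varphi_{M_ly}Z^y)\Big)T_l^*.
$$
Each coefficient $\varphi_y$, $y\ne0$, occurs here exactly once. Hence Lemma \ref{Lem.rot} and \eqref{6.jen} give $\Cx(D)\le Cn^3J+6\cdot4^w2^{n-n/(4w)}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th6}]
It remains to prove the upper bounds. Following \cite{MVBS}, we use the cosine-sine decomposition. It represents any unitary matrix of even order as $V_1\exp(iY\otimes\Theta)V_2$, where $V_1,V_2$ are block diagonal unitaries with two equal-sized blocks and $\Theta$ is real and diagonal.

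Let $\mathcal U_j$ be the group of unitaries which are block diagonal with respect to the computational basis of the first $j$ qubits. Applying the decomposition to each block, we write every element of $\mathcal U_j$ as
$$
V_1\exp(iY_{j+1}\Theta)V_2,\qquad V_1,V_2\in\mathcal U_{j+1},
$$
where $\Theta$ is a real diagonal operator on the qubits other than $j+1$. A one-qubit unitary conjugates the middle factor to the diagonal operator $\exp(iZ_{j+1}\Theta)$.

Since $\mathcal U_n$ consists of diagonal matrices, induction shows that every $U\in\mathcal U_0$ is a product of $2^{n+1}-1$ diagonal unitaries and at most $2^{n+1}$ one-qubit unitaries. By Lemma \ref{Lem.diag},
\begin{equation}\label{6.up}
\Cx(U)\le C\,4^n\Big(\frac{n^4}{\#\mathcal F}+2^{2w-n/(4w)}\Big).
\end{equation}

If $\Gamma$ is complete, take $w=\lfloor\sqrt{n/\log n}\rfloor$ and let $\mathcal F$ consist of all vectors with exactly $w$ ones. Then
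$$
\#\mathcal F\ge(n/w)^w\ge2^{(\frac12-o(1))\sqrt{n\log n}},\qquad2w-\frac n{4w}\le-\Big(\frac14-o(1)\Big)\sqrt{n\log n},
$$
and \eqref{6.up} gives \eqref{6.all}.

For a general graph, take $w=\lfloor\sqrt n/4\rfloor$ and let $\mathcal F$ consist of the nonzero vectors supported in one fixed connected set of $w$ vertices. Then $\#\mathcal F=2^w-1$ and $2w-n/(4w)\le-\sqrt n/2$. This gives \eqref{6.loc} and completes the proof.
\end{proof}

We turn to the Riemannian metrics of \cite{NDGD,DN}. Let $\Gamma$ be complete and $q\ge1$. All traceless Hamiltonians are now allowed, and the length of a path is
$$
\int\Big(\sum_{P\in\mathcal P_1}h_P(t)^2+q\sum_{P\notin\mathcal P_1}h_P(t)^2\Big)^{1/2}dt.
$$
Let $\Cx_q(U)$ be the corresponding distance from $1$ to $U$, modulo a global phase. The value $q=\infty$ is allowed and corresponds to the sub-Riemannian limit.

\begin{corollary}\label{Cor.q}
For large $n$ and all $1\le q\le\infty$,
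$$
\min\Big\{\frac{\sqrt q}2,\ 4^n2^{-5\sqrt{n\log n}}\Big\}\le\Cx_q(U)\le\min\Big\{\pi\sqrt q,\ 4^n2^{-\frac15\sqrt{n\log n}}\Big\}.
$$
The upper bound holds for every $U$, and the lower one holds outside a set of Haar measure at most $2^{1-4^n/16}$.
\end{corollary}

\begin{proof}
Clearly $\Cx_q\le\Cx$. Writing $U=e^{-iH}$ with $\|H\|\le\pi$ and removing the trace of $H$, we also get $\Cx_q(U)\le\pi\sqrt q$.

Conversely, suppose that a path of length $\ell\le\sqrt q/2$ leads to $U$. Delete from its Hamiltonian all strings outside $\mathcal P_1$, and let $V$ be the new endpoint. Differentiating $V(t)^*U(t)$, we find $\|U-V\|_2\le\ell/\sqrt q\le1/2$. Since $\#\mathcal P_1\le9n^2$, we have $\Cx(V)\le3n\ell$. Therefore
$$
\Cx_q(U)\ge\min\{\sqrt q/2,\ \Cx_*(U)/(3n)\},
$$
and \eqref{5.haar} finishes the proof.
\end{proof}

\begin{corollary}\label{Cor.sharp}
Let $\Gamma$ be complete, let $n$ be large and put $L:=4^n2^{-\frac15\sqrt{n\log n}}$. With Haar probability tending to one,
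$$
\Cx(U)\le L\qquad\text{and}\qquad G_{1/2}(U)\ge L\,2^{\frac18\sqrt{\log(2\Delta)\log(2L)}}.
$$
Thus the factor $\Phi$ in the first estimate of \eqref{4.main} is optimal up to the constant in the exponent. In particular, no estimate $G_{1/2}(U)\le\operatorname{poly}(n)(1+\Cx(U))$ is possible.
\end{corollary}

\begin{proof}
Combine \eqref{6.all} with the second inequality of \eqref{5.haar}, and use $\log(2L)\le2n$ and $\sqrt2/8<1/5$.
\end{proof}

\section{Examples and concluding remarks}\label{s7}

We close with two further consequences and with the questions which our method leaves open.

\begin{example}\label{Ex1}
The dependence on $\eb$ in Theorem \ref{Th4} cannot be made polylogarithmic, even for $L=1$ on a chain of qubits. Let $\eta:=2^{-8n^2}$ and $\eb:=\eta/8$. For every choice of signs $s=(s_y)_{y\ne0}$, put
$$
U_s:=\exp\Big(i\eta\sum_{y\ne0}s_yZ^y\Big).
$$
Lemma \ref{Lem.rot} with $w=n$ gives $\Cx(U_s)\le3\cdot2^n4^n2^{-4n}\le1$.

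If $s\ne s'$, then $U_s^*U_{s'}=e^{i\psi}$, where $\psi$ is real and diagonal and $2\eta\le\|\psi\|_2\le\|\psi\|\le1$. Hence $\|U_s-U_{s'}\|\ge\eta>4\eb$. Let $G:=\max_sG_\eb(U_s)$. Each $U_s$ lies within $2\eb$ of a center of an $\eb$-covering of $\mathcal S_G$, and different $s$ require different centers. By \eqref{2.circ}, $2^n-1\le CG\log(nG/\eb)$. Therefore, for large $n$,
$$
G\ge c\,n^{-2}2^n\ge2^{\frac13\sqrt{\log(1/\eb)}}.
$$
So $G_\eb(U)$ is not bounded by any polynomial in $n$, $\Cx(U)$ and $\log(1/\eb)$.
\end{example}

\begin{example}
Consider the least length needed to prepare a given unit vector $\psi$ from a fixed computational basis state, up to a phase. The moduli of the coordinates of $\psi$ can be produced by $n$ operators $\exp(iY_j\Theta_j)$, where $\Theta_j$ is diagonal and acts on the first $j-1$ qubits. One more diagonal unitary produces the phases. So the length $(n+1)(\Lambda+C)$ is sufficient, with $\Lambda$ from \eqref{6.diag}.

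On the other hand, a uniformly distributed $\psi$ has overlap at least $1/2$ with a fixed unit vector with probability $(3/4)^{N-1}$. As in Theorem \ref{Th5}, preparing a typical $\psi$ within distance $1/2$ requires $\HH_{1/2}(\mathcal B_L)\ge cN$, and hence $L\ge cN/(n^4\Phi(N))$.

Thus the worst and the typical state both have geometric complexity $2^n2^{-\Theta(\sqrt{n\log n})}$ on the complete graph, and $2^n2^{-\Theta(\sqrt n)}$ on graphs of bounded degree.
\end{example}

\begin{remark}
Let $\tau(U)$ be the minimal time needed to reach $U$, up to a phase, under the constraints $|h_P(t)|\le1$ and with no restriction on the bandwidth. Then $\Cx(U)/(9n^2)\le\tau(U)\le\Cx(U)$. The factor $9n^2$ is absorbed when \eqref{5.haar} is weakened to the lower bounds of Theorem \ref{Th6}. So \eqref{6.all} and \eqref{6.loc} hold for $\tau$ as well.
\end{remark}

\begin{remark}
The constants $5$ and $1/5$ in Theorem \ref{Th6} are not optimal, and the upper bounds improve on $4^n$ only for very large $n$. We do not know whether $(2n-\log\max_U\Cx(U))/\sqrt{n\log n}$ has a limit for the complete graph.

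We have also not treated the metrics of \cite{Br1,Br2} in which the penalty increases gradually with the weight of a string. There the directions which cannot be discarded are exponentially many, so the numbers $D_k$ in Theorem \ref{Th3} are too large to give the exact growth rate of the diameter. A projector which also takes the size of the coefficients into account seems to be needed.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BL} T. Barthel and J. Lu, \emph{Fundamental limitations for measurements in quantum many-body systems}, Phys. Rev. Lett. 121 (2018), 080406.
\bibitem{BLM} K. Beauchard, J. Le Borgne and F. Marbach, \emph{On expansions for nonlinear systems: error estimates and convergence issues}, C. R. Math. 361 (2023), 97--189.
\bibitem{BACS} D. Berry, G. Ahokas, R. Cleve and B. Sanders, \emph{Efficient quantum algorithms for simulating sparse Hamiltonians}, Comm. Math. Phys. 270 (2007), 359--371.
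\bibitem{BCSWW} D. Berry, A. Childs, Y. Su, X. Wang and N. Wiebe, \emph{Time-dependent Hamiltonian simulation with $L^1$-norm scaling}, Quantum 4 (2020), 254.
\bibitem{BCHKP} F. Brand\~ao, W. Chemissany, N. Hunter-Jones, R. Kueng and J. Preskill, \emph{Models of quantum complexity growth}, PRX Quantum 2 (2021), 030316.
\bibitem{Br1} A. Brown, \emph{A quantum complexity lower bound from differential geometry}, Nature Physics 19 (2023), 401--406.
\bibitem{Br2} A. Brown, \emph{Polynomial equivalence of complexity geometries}, Quantum 8 (2024), 1391.
\bibitem{BS} A. Brown and L. Susskind, \emph{Second law of quantum complexity}, Phys. Rev. D 97 (2018), 086015.
\bibitem{CHH} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan, \emph{Incompressibility and spectral gaps of random circuits}, arXiv:2406.07478.
\bibitem{CV} V. Chepyzhov and M. Vishik, \emph{Attractors for Equations of Mathematical Physics}, Amer. Math. Soc., Providence, RI, 2002.
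\bibitem{CBC} L. Clinton, J. Bausch and T. Cubitt, \emph{Hamiltonian simulation algorithms for near-term quantum hardware}, Nature Commun. 12 (2021), 4989.
\bibitem{DN} M. Dowling and M. Nielsen, \emph{The geometry of quantum computation}, Quantum Inf. Comput. 8 (2008), 861--899.
\bibitem{Kn} E. Knill, \emph{Approximation by quantum circuits}, arXiv:quant-ph/9508006.
\bibitem{Ly} T. Lyons, \emph{Differential equations driven by rough signals}, Rev. Mat. Iberoamericana 14 (1998), 215--310.
\bibitem{MVBS} M. M\"ott\"onen, J. Vartiainen, V. Bergholm and M. Salomaa, \emph{Quantum circuits for general multiqubit gates}, Phys. Rev. Lett. 93 (2004), 130502.
\bibitem{Ni} M. Nielsen, \emph{A geometric approach to quantum circuit lower bounds}, Quantum Inf. Comput. 6 (2006), 213--262.
\bibitem{NDGD} M. Nielsen, M. Dowling, M. Gu and A. Doherty, \emph{Quantum computation as geometry}, Science 311 (2006), 1133--1135.
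\bibitem{PQSV} D. Poulin, A. Qarry, R. Somma and F. Verstraete, \emph{Quantum simulation of time-dependent Hamiltonians and the convenient illusion of Hilbert space}, Phys. Rev. Lett. 106 (2011), 170501.
\bibitem{Su} H. Sussmann, \emph{A product expansion for the Chen series}, in: Theory and Applications of Nonlinear Control Systems, North-Holland, 1986, 323--335.
\bibitem{WBHS} N. Wiebe, D. Berry, P. H\o yer and B. Sanders, \emph{Higher order decompositions of ordered operator exponentials}, J. Phys. A 43 (2010), 065203.
\bibitem{Wi} R. Wilcox, \emph{Exponential operators and parameter differentiation in quantum physics}, J. Math. Phys. 8 (1967), 962--982.
\bibitem{XKSZ} Y. Xiong, A. Kostianko, C. Sun and S. Zelik, \emph{Entropy estimates for uniform attractors of dissipative PDEs with non translation-compact external forces}, arXiv preprint, February 2022.
\end{thebibliography}
\end{document}
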